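\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Cp}{\mathbb C_p}
\newcommand{\bQp}{\overline{\mathbb Q}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fS}{\mathfrak S}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sE}{\mathsf E}
\newcommand{\brho}{\overline\rho}
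\newcommand{\br}{\overline r}
\newcommand{\bchi}{\overline\chi}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\crys}{\mathrm{cr}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\WD}{WD}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\cyc}{cyc}

\begin{document}

\title[The Breuil--M\'ezard conjecture at every prime]{The Breuil--M\'ezard conjecture for $\GL_n$ and its inner forms at every prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric Breuil--M\'ezard conjecture for $\GL_n$ over a finite extension of $\Q_p$, in its potentially crystalline and potentially semi-stable forms. There is no hypothesis on the prime, the dimension, the field, the regular weight, the inertial type or the residual representation; in particular $p$ may divide $2n$. The identity of cycles holds for each conjugacy class of monodromy operators separately, and it yields the corresponding statement for every inner form of $\GL_n$.
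\end{abstract}

\maketitle
\tableofcontents

\section*{Notation}

\begin{itemize}
\item $p$ is any prime. $K/\Q_p$ is a finite extension with uniformizer $\varpi_K$, residue field $k$ of order $q$, and maximal unramified subfield $K_0$. Its Galois, Weil and inertia groups are $G_K$, $W_K$, $I_K$.

\item The coefficient field $E\subset\bQp$ is finite over $\Q_p$, with integers $\cO$, uniformizer $\varpi$ and residue field $\F$. We enlarge it without comment; in particular the irreducible components under discussion are always geometrically irreducible. We fix $\bQp\simeq\mathbb C$.

\item The cyclotomic character $\epsilon$ has Hodge--Tate weight $1$ and reduction $\omega$. Fontaine's functors, including $\WD$, are covariant. Class field theory and the local Langlands correspondence $\rec$ match uniformizers with geometric Frobenius elements. Other conventions lead to the duals of the representations of $\GL_n(\cO_K)$ used below.

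\item A \emph{weight} is a tuple of integers $\lambda=(\lambda_{\kappa,1}\geq\dots\geq\lambda_{\kappa,n})$, indexed by $\kappa:K\to E$. We write $V_\lambda$ for the algebraic representation of $\mathrm{Res}_{K/\Q_p}\GL_n$ of highest weight $\lambda$.

\item For a compact $p$-adic Lie group $J$, $\mathsf R(J)$ is the Grothendieck group of finite-dimensional smooth $\overline\F_p$-representations. A finite-dimensional continuous $\bQp$-representation $V$ has a reduction $[\overline V]\in\mathsf R(J)$. Smooth representations denoted $\sigma$ are finite-dimensional.

\item $\cZ(M)$ is the cycle of a finite module $M$, in the dimension fixed by the context.
\end{itemize}

\section{Introduction}

Fix an integer $n\geq1$ and put $d=[K:\Q_p]n(n-1)/2$. Let $\lambda$ be a weight, and let $\tau$ be an inertial type, that is, an $n$-dimensional representation of $I_K$ with open kernel which extends to $W_K$. A representation $\rho$ of $G_K$ has \emph{weight} $\lambda$ if it is de Rham with Hodge--Tate weights $\lambda_{\kappa,i}+n-i$. It has \emph{inertial type} $\tau$ if $\WD(\rho)|_{I_K}\simeq\tau$. For continuous $\brho:G_K\to\GL_n(\F)$, let $R^\square(\brho)$ be the universal lifting ring.

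\begin{theorem}[Kisin \cite{Ki08}, Emerton--Gee \cite{EG23}]\label{known}
(i) The lifts of $\brho$ of weight $\lambda$ and inertial type $\tau$ are the $\bQp$-points of a unique reduced $\cO$-flat quotient $R^{\lambda,\tau}(\brho)$ of $R^\square(\brho)$. The potentially crystalline ones similarly define $R^{\lambda,\tau}_\crys(\brho)$. These rings are zero or equidimensional of dimension $1+n^2+d$, and $R^{\lambda,\tau}_\crys(\brho)[1/p]$ is regular.

(ii) They are versal rings of $\cO$-flat closed substacks $\cX^{\lambda,\tau}$ and $\cX^{\lambda,\tau}_\crys$ of the stack $\cX_n$ of \'etale $(\varphi,\Gamma)$-modules of rank $n$. The stack $\cX_{n,\rm red}$ is equidimensional of dimension $d$, and the special fibres of these substacks are supported on unions of its irreducible components.
\end{theorem}

Let $Z(\cX_n)$ be the free abelian group on the components of $\cX_{n,\rm red}$. For a substack $\mathcal Y$ as in (ii), let $\cZ(\mathcal Y_\F)\in Z(\cX_n)$ be the cycle of its special fibre.

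The \emph{monodromy type} of a Weil--Deligne representation $(r,N)$ is the isomorphism class $\ft=(\tau,N)$ of $(r|_{I_K},N)$. Choose a tempered irreducible representation $\pi_\ft$ of $\GL_n(K)$ with parameter of type $\ft$. Generic irreducible representations are fully induced from essentially square-integrable ones, so all those of type $\ft$ have the same restriction to $\GL_n(\cO_K)$. For a smooth representation $\sigma$ of $\GL_n(\cO_K)$ put
\[\langle\sigma,\ft\rangle=\dim\Hom_{\GL_n(\cO_K)}(\sigma,\pi_\ft).\]
This vanishes for almost all $\ft$. By Schneider--Zink \cite{SZ} (see \cite[\S3]{Sh}), every finitely supported integer-valued function of $\ft$ arises from a virtual $\sigma$. Moreover there are representations $\sigma(\tau)$ and $\sigma^\crys(\tau)$ giving the indicator functions of the set of all types $(\tau,N)$, and of the single type $(\tau,0)$.

\begin{conjecture}[Breuil--M\'ezard \cite{BM}; Emerton--Gee {\cite[Conjecture 8.2.2]{EG23}}]\label{conj}
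There is a homomorphism $\cyc:\mathsf R(\GL_n(\cO_K))\to Z(\cX_n)$ such that, for all $\lambda$ and $\tau$,
\[\cZ(\cX^{\lambda,\tau}_\F)=\cyc[\overline{V_\lambda\otimes\sigma(\tau)}],\qquad
\cZ(\cX^{\lambda,\tau}_{\crys,\F})=\cyc[\overline{V_\lambda\otimes\sigma^\crys(\tau)}].\]
\end{conjecture}

By \cite[\S8.3]{EG23}, this is equivalent to the corresponding formulas for the cycles, or the Hilbert--Samuel multiplicities, of $R^{\lambda,\tau}(\brho)/\varpi$ and $R^{\lambda,\tau}_\crys(\brho)/\varpi$ for all $\brho$.

For $\GL_2(\Q_p)$ and $p\geq5$, Hu and Tan \cite{HT} treated the split non-scalar $\brho$, which finished the work of Kisin \cite{KiFM} and Pa\v{s}k\={u}nas \cite{Pa15}. The primes $2$ and $3$ were completed by Pa\v{s}k\={u}nas and Tung \cite{Pa16,Tu3,Tu2}. For other groups the results have been partial.
\begin{itemize}
\item Gee and Kisin \cite{GK} treat $n=2$, $\lambda=0$, $p>2$.
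\item Bartlett, Le Hung and Levin \cite{BLL} treat the potentially crystalline case with $n=3$, $\lambda=0$, $p\geq5$.
\item Matsumoto \cite{Mat} allows all weights for $\GL_2(\Q_{p^2})$, under a genericity condition on $\brho$.
\item Small weights are studied in \cite{LLLM,FL} for generic tame types, and in \cite{Ba} for crystalline representations.
\end{itemize}
Emerton and Gee \cite{EG14} relate the general conjecture to automorphy lifting, through a globalization that requires $p\nmid2n$.

We prove the whole conjecture, in a sharper form. Each irreducible component of $R^{\lambda,\tau}(\brho)$ has a generic monodromy type (Lemma \ref{types}). Let $R^{\lambda,\ft}(\brho)$ be the reduced quotient defined by the components of type $\ft$. These are the versal rings of a closed substack $\cX^{\lambda,\ft}$ (Lemma \ref{strata}).

\begin{theorem}\label{main}
Let $p$, $K$ and $n$ be arbitrary. There is a unique homomorphism $\cyc:\mathsf R(\GL_n(\cO_K))\to Z(\cX_n)$ such that
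\begin{equation}\label{maineq}
\cyc[\overline{V_\lambda\otimes\sigma}]=\sum_\ft\langle\sigma,\ft\rangle\,\cZ(\cX^{\lambda,\ft}_\F)
\end{equation}
for every weight $\lambda$ and every smooth representation $\sigma$ of $\GL_n(\cO_K)$. It takes each Serre weight to an effective cycle. In particular Conjecture \ref{conj} holds, and so do its versions for lifting rings at every $\brho$.
\end{theorem}

The formulation \eqref{maineq} follows Shotton's for $\ell\neq p$ \cite{Sh} and Dotto's for $\ell=p$ \cite{Do}. When $p\nmid n$ the determinant can be fixed by twisting (Remark \ref{det}), which recovers the identities of \cite{HT}. We do not compute the cycles attached to individual Serre weights.

As in \cite{KiFM,GK,EG14}, the identities come from patched modules that are supported on every component. Three difficulties have to be overcome.

The first is to reach the crystalline components. We show that every crystalline representation is potentially diagonalizable in the sense of \cite{BGGT}. Its Breuil--Kisin module is joined to a diagonal one by means of convolution and a torus action; this geometric step is close to \cite{KiFF,BLL}. The modules along the way usually do not come from crystalline representations. However, each defines an isocrystal with a $B_\dR^+$-lattice. Since $\overline K$ is dense in $B^+_\dR$, a small perturbation makes this lattice come from a filtration over a finite extension of $K$.

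The second is monodromy. The same perturbation shows that, after base change, every semi-stable component meets a crystalline one. We cross the intersection by a parity argument for self-dual lattices. This is a form of Ribet's level raising \cite{Ri}, carried out at $p$ on the patched module. The self-duality of patched modules was exploited earlier by Manning \cite{Man}.

The third is the case $p\mid2n$. We never globalize $\brho$ itself. We make it one block of a representation of prime dimension $m>\max(p,n+1)$, and globalize that by inducing a character. The residual image over the CM field then has order prime to $p$, and patching works even for $p=2$ (compare \cite{Th}). The identities in dimension $n$ are extracted by Hida theory for a parabolic subgroup of $\GL_m$, of the kind used in \cite{BD}.

\medskip
Keeping track of monodromy lets us pass to an inner form $G'=\GL_r(D)$ of $\GL_n(K)$. Write $\pi_\ft=\delta_1\times\dots\times\delta_s$ with $\delta_i$ square-integrable. If the corresponding Levi subgroup transfers to $G'$, let $\pi'_\ft$ be the representation induced from the Jacquet--Langlands transfers of the $\delta_i$. Otherwise put $\pi'_\ft=0$.

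\begin{theorem}\label{inner}
For every inner form $G'$ of $\GL_n(K)$ and every compact open subgroup $J'\subset G'$, there is a unique homomorphism $\cyc':\mathsf R(J')\to Z(\cX_n)$ such that
\[\cyc'[\overline{V_\lambda\otimes\sigma'}]=\sum_\ft\dim\Hom_{J'}(\sigma',\pi'_\ft)\,\cZ(\cX^{\lambda,\ft}_\F)\]
for every weight $\lambda$ and every smooth representation $\sigma'$ of $J'$.
\end{theorem}

For $G'=D^\times$ and $J'=\cO_D^\times$ this is the conjecture studied by Gee--Geraghty \cite{GG} and Dotto \cite{Do}, who reduce it to the split case.

Section 2 contains the local construction. Section 3 sets up patching in dimension $m$, and Section 4 determines the support of the patched modules. Theorems \ref{main} and \ref{inner} are proved in Sections 5 and 6.

\section{Preparations on families of semi-stable representations}

\subsection{The type of a component}\label{wd}

Let $\cW_\tau$ be the scheme of Weil--Deligne representations $(r,N)$ on a fixed space with $r|_{I_K}=\tau$. We use two known facts.
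\begin{enumerate}
\item[(W1)] The ring $R^{\lambda,\tau}(\brho)[1/p]$ carries a family of Weil--Deligne representations interpolating $\WD$. Its completion at a closed point is formally smooth over the deformation groupoid of the Weil--Deligne representation at that point \cite[\S\S2.7, 3.2, 3.3]{Ki08}, \cite[\S3]{BG}.
\item[(W2)] A closed point $\rho$ is regular if and only if there is no non-zero morphism $\WD(\rho)\to\WD(\rho)(1)$. This holds when $\WD(\rho)^{\rm F\text{-}ss}=\rec(\pi)$ with $\pi$ generic \cite[\S\S1.1, 1.2]{Al}.
\end{enumerate}
Here and below, regularity refers to the whole ring, so a regular point lies on just one component.

\begin{lemma}\label{types}
All regular closed points of an irreducible component of $R^{\lambda,\tau}(\brho)[1/p]$ have the same monodromy type $\ft$. Up to conjugation, their Weil--Deligne representations are Zariski dense in the locus $\cW_\ft\subset\cW_\tau$ of type $\ft$.
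\end{lemma}

\begin{proof}
Let $H$ be the centralizer of $\tau$. The locus $\cW_\ft$ is fibred over the $H$-orbit of $N$, and the fibres are torsors under the connected group $Z_H(N)$. So it is irreducible and locally closed, of dimension $\dim H$. The closures of the finitely many $\cW_\ft$ are therefore the components of $\cW_\tau$, and a regular point of $\cW_\tau$ has a neighbourhood inside a single $\cW_\ft$. By (W1), the type at a regular closed point is thus the type at the generic point of its component. Density follows from the flatness in (W1).
\end{proof}

\subsection{Perturbing period matrices}

An \emph{interval} is the affinoid $E$-algebra $A$ of the closed unit disc, with coordinate $s$, minus finitely many open discs of radius $<1$ containing neither $0$ nor $1$. It is a principal ideal domain. Finitely many points of $\Cp\setminus\{0,1\}$ can be avoided by an interval defined over $\Q_p$. Hence a polynomial in $(\Cp\otimes_{\Q_p}E)[s]$ that is invertible at $0$ and $1$ becomes a unit in $\Cp\hot A$ for a suitable interval $A$.

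Put $B^+=A_{\rm cris}[1/p]$, a $\Q_p$-Banach algebra, and
\[B_A=(B^+\hot A)[1/t],\qquad B^+_{\dR,A}=\varprojlim_r\,(B^+_\dR/t^r)\hot A,\qquad\cL=(B^+_{\dR,A})^n,\]
with tensor products over $\Q_p$. Fontaine's fundamental exact sequence splits as a sequence of $\Q_p$-Banach spaces. Therefore
\begin{equation}\label{fund}
0\to A\to t^{-r}(B^+\hot A)^{\varphi=p^r}\to t^{-r}B^+_{\dR,A}/B^+_{\dR,A}\to0
\end{equation}
is exact and has a continuous $A$-linear splitting. In particular $B_A^{\varphi=1}\cap B^+_{\dR,A}=A$. We also use Colmez's theorem \cite{Co} that $\overline K$ is dense in each Banach space $B^+_\dR/t^r$.

\begin{lemma}\label{perturb}
Let $Y\in\GL_n(B_A)$. There is an integer $r$ with the following property. If $\gamma\in\GL_n(B^+_{\dR,A})$ is close enough to $1$ modulo $t^r$, then $YZ\cL=\gamma Y\cL$ for some $Z\in\GL_n(B_A^{\varphi=1})$.
\end{lemma}

\begin{proof}
Choose $c$ with $t^c\cL\subset Y\cL\subset t^{-c}\cL$, and take $r=2c$. The module $Q=Y^{-1}t^{-c}\cL/\cL$ is closed in $t^{-r}\cL/\cL$, being the kernel of a continuous map. Let $\varsigma$ be the section given by \eqref{fund}, and let $e_1,\dots,e_n$ be the standard basis of $\cL$. Consider the equation
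\[w+Y^{-1}(\gamma^{-1}-1)Y(e_i+\varsigma(w))=0\qquad(w\in Q).\]
Its second term is a composite of three maps: a fixed continuous affine map $Q\to t^{-c}\cL/t^c\cL$, the operator $\gamma^{-1}-1$, and a fixed continuous linear map to $Q$. For $\gamma$ close to $1$ modulo $t^r$, the contraction principle gives a solution $w_i$, which tends to $0$ with $\gamma-1$.

Let $Z$ have columns $e_i+\varsigma(w_i)$. It is fixed by $\varphi$, and $Y^{-1}\gamma^{-1}YZ$ has entries in $B^+_{\dR,A}$. Hence $\det Z\in B_A^{\varphi=1}\cap B^+_{\dR,A}=A$. It is close to $1$ in $t^{-nr}(B^+\hot A)$, hence in $A$, so it is a unit. Thus $Z$ is invertible and $Y^{-1}\gamma^{-1}YZ\in\GL_n(B^+_{\dR,A})$.
\end{proof}

Fix integers $h=(h_{\kappa,i})$, which will be the jumps of the Hodge filtration. Using $K\otimes E=\prod_\kappa E$, put $\Lambda=\diag(t^{-h_{\kappa,i}})\cL$. Choose compatible $p$-power roots $\varpi_K^\flat$ of $\varpi_K$ and let $\ell=\log([\varpi_K^\flat]/\varpi_K)\in B_\dR^+$. Then $B_{\rm st}=B_{\rm cris}[\ell]$, with monodromy $-d/d\ell$.

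\begin{lemma}\label{family}
Let $D=(K_0\otimes A)^n$ be a $(\varphi,N)$-module, $K'/K$ a finite extension, and $g\in\GL_n(K'\otimes A)$. Suppose that the columns of $Y\in\GL_n(B_A)$ are fixed by $\varphi$ in $B_A\otimes_{K_0\otimes A}D$, and that
\[\exp(\ell N)Y\cL=g\Lambda.\]
Then there is a continuous $\rho_A:G_{K'}\to\GL_n(A)$ whose specialization at each closed point $a$ is semi-stable. Its filtered module is $K'_0\otimes_{K_0}D_a$, with the filtration that has jumps $h$ along the columns of $g(a)$.
\end{lemma}

\begin{proof}
Put $Y'=\exp(\ell N)Y$ and $\rho_A(\eta)=Y'^{-1}\eta(Y')$ for $\eta\in G_{K'}$. Writing $\eta(\ell)=\ell+c(\eta)t$, we have
\[\rho_A(\eta)=Y^{-1}\exp(c(\eta)tN)\,\eta(Y)\in\GL_n(B_A).\]
This is fixed by $\varphi$, because $tN$ commutes with $\varphi$. It preserves $\cL$, because $\eta$ preserves $g\Lambda$. So it lies in $\GL_n(A)$ and defines a homomorphism. The formula shows continuity with values in $t^{-r}M_n(B^+\hot A)$ for some $r$, and $A$ is a closed subspace of $t^{-r}(B^+\hot A)$. Finally, $Y'(a)$ is a comparison isomorphism over $B_{\rm st}$ respecting $G_{K'}$, $\varphi$, $N$ and the filtrations.
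\end{proof}

Conversely, a semi-stable representation of $G_K$ over $E$ gives data $(D,Y,g)$ of this kind over $E$, with $K'=K$.

Let $\rho_0,\rho_1$ be representations of open subgroups of $G_K$. A \emph{path} between them is a continuous $\rho_A:G_{K'}\to\GL_n(A)$, for some interval $A$ and finite $K'/K$, which equals $\rho_i|_{G_{K'}}$ at $s=i$ and whose specializations are all semi-stable with jumps $h$. It is \emph{crystalline} if they are all crystalline. Conjugating by a matrix $(1-s)g_0+sg_1$ and shrinking the interval, we can replace the ends by any isomorphic representations.

\begin{proposition}\label{killN}
A semi-stable representation $\rho$ is joined by a path to a crystalline representation whose $\varphi$-module is a scalar extension of that of $\rho$.
\end{proposition}

\begin{proof}
Let $(D,Y,g)$ be the data of $\rho$ and let $A=E\langle s\rangle$. For $a\in\overline K$ close to $\ell$ modulo $t^r$, Lemma \ref{perturb} applies to $\gamma=\exp((1-s)(\ell-a)N)$. The resulting $Z$ satisfies
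\[\exp(s\ell N)YZ\cL=\exp((s-1)aN)\,g\Lambda.\]
Apply Lemma \ref{family} to $(\varphi,sN)$ and $YZ$, with $K'=K(a)$.
\end{proof}

\subsection{Crystalline paths}

Put $\fS=W(k)\llbracket u\rrbracket\otimes_{\Z_p}\cO$, embedded in $A_{\inf}\otimes\cO$ by $u\mapsto[\varpi_K^\flat]$. Let $\sE(u)$ be the Eisenstein polynomial of $\varpi_K$. The notation $\langle s\rangle$ means the $p$-adic completion of a polynomial ring, and $\varphi(s)=s$.

\begin{lemma}\label{periods}
Let $X\in M_n(\fS\langle s\rangle)$ be such that $\sE^cX^{-1}\in M_n(\fS\langle s\rangle)$ for some $c$. Assume that $X\bmod\varpi$ is upper triangular, with diagonal independent of $s$. Put $A=E\langle s\rangle$ and $\Phi=X|_{u=0}$. Then
\[\Psi=\lim_j X\varphi(X)\cdots\varphi^j(X)\bigl(\Phi\varphi(\Phi)\cdots\varphi^j(\Phi)\bigr)^{-1}\]
exists over $B^+\hot A$, and $\varphi(\Psi)$ is invertible there. There is $Y\in\GL_n(B_A)$ with
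\[\Phi\varphi(Y)=Y,\qquad Y\cL=\Psi^{-1}\cL=\Phi\varphi(\Psi)^{-1}X^{-1}\cL.\]
\end{lemma}

\begin{proof}
The $j$-th difference in the sequence is divisible by $p^{-c(j+1)}u^{p^j}$. In $A_{\rm cris}$ the element $u^{p^j}$ is divisible by $\lfloor p^j/\deg\sE\rfloor!$, so the limit exists. It satisfies $X\varphi(\Psi)=\Psi\Phi$. Since $\varphi(\sE)$ is a unit of $B^+$, the determinant of $\varphi(\Psi)$ is a product of units tending to $1$, hence a unit.

Next we solve $X\varphi(T)=T$ with $T\in\GL_n((W(\Cp^\flat)\otimes\cO)\langle s\rangle)$. Modulo $\varpi$ the diagonal can be trivialized over $\Cp^\flat\otimes\F$, since $\Cp^\flat$ is algebraically closed. The operator $\varphi-1$ is surjective on $(\Cp^\flat\otimes\F)[s]$. This lets us treat the superdiagonals one at a time, and then the successive powers of $\varpi$.

Let $\mu=[\varepsilon]-1$, where $\varepsilon$ is a compatible system of primitive $p$-power roots of unity, and let $\mu_1=\varphi^{-1}(\mu)$. Then $\varphi(\mu_1)/\mu_1$ is a unit multiple of $\sE$ in $A_{\inf}$. So the entries of $T^{-1}$, and those of $\mu_1^cT$, form vectors $y$ with $\varphi(y)=Cy$ for a matrix $C$ over $(A_{\inf}\otimes\cO)\langle s\rangle$.

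Such a vector has entries in $(A_{\inf}\otimes\cO)\langle s\rangle$. Indeed, its class modulo this ring and $p^j$ is killed by some non-zero Teichm\"uller element $[b]$. The equation shows that the class is then killed by $[b^{1/p}]$, and inductively by all $[b^{1/p^i}]$. No non-zero element of $\Cp^\flat/\cO_{\Cp^\flat}$ has this property, so the class vanishes by d\'evissage.

Both $\mu_1$ and $\sE$ divide $t$ in $B^+$, and $\mu_1$ is a unit in $B_\dR^+$. Thus $T,\Psi\in\GL_n(B_A)$ and $T\cL=\cL$. Take $Y=\Psi^{-1}T$.
\end{proof}

\begin{proposition}\label{diag}
A crystalline representation $\rho$ is joined by a finite chain of crystalline paths to a direct sum of characters.
\end{proposition}

\begin{proof}
\emph{Step 1: the Breuil--Kisin matrix.} After twisting and enlarging $K$, we may assume that all $h_{\kappa,i}\geq0$ and that $\rho$ has a lattice with trivial reduction. By \cite[\S\S1.2, 1.3, 2.1]{Ki06}, this lattice has a Breuil--Kisin module, free over $\fS$, whose Frobenius matrix $X$ has the following properties.
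\begin{itemize}
\item The $\varphi$-module $D_{\rm cris}(\rho)$ has matrix $\Phi=X|_{u=0}$, and $\mathrm{Fil}^0(B_\dR\otimes D_{\rm cris}(\rho))$ is $\Psi^{-1}\cL$.
\item The determinant of $X$ divides a power of $\sE$, and the elementary divisors of $X$ at $u=\kappa(\varpi_K)$ have exponents $h_\kappa$.
\end{itemize}
Modulo $\varpi$, the module is a lattice in the trivial \'etale $\varphi$-module. Intersecting it with a $\varphi$-stable full flag, we may take $X\bmod\varpi$ upper triangular.

\emph{Step 2: factorization.} We have $\fS=\prod_{j:k\to\F}\cO\llbracket u\rrbracket$. Let $\sE_\kappa$ be $u-\kappa(\varpi_K)$ in the factor below $\kappa$, and $1$ in the others. Put $d_{\kappa,l}=\#\{i:h_{\kappa,i}\geq l\}$ for $l\geq1$. We claim that
\begin{equation}\label{factor}
X=\prod_\kappa\prod_l(1-e_{\kappa,l}+\sE_\kappa e_{\kappa,l})\cdot P,
\end{equation}
where $e_{\kappa,l}\in M_n(\cO)$ is an idempotent of rank $d_{\kappa,l}$, $P\in\GL_n(\fS)$, and all of them are upper triangular modulo $\varpi$.

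Let $U\subset\cO^n$ be the saturation of the column space of $X(\kappa(\varpi_K))$. By the Bruhat decomposition, $U\bmod\varpi$ is the image of a coordinate subspace under an invertible upper triangular matrix. Hence $U$ is the kernel of an idempotent $e$ that is upper triangular modulo $\varpi$. We can divide $X$ on the left by $1-e+\sE_\kappa e$, and this lowers each positive exponent at $\kappa$ by one. Iterating proves the claim.

Call an expression \eqref{factor} with these ranks \emph{good} if it has exponents $h_\kappa$ at every $\kappa$. The $i$-th exterior power of any such expression vanishes at $\kappa(\varpi_K)$ to order at least the sum of the $i$ smallest entries of $h_\kappa$. Goodness means equality for all $i$. It is therefore a Zariski open condition on the idempotents in characteristic zero, and nested diagonal idempotents satisfy it. The scheme of idempotents of given rank is smooth over $\cO$ with irreducible fibres. So every tuple of idempotents over $\F$ has a good lift.

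\emph{Step 3: a chain modulo $\varpi$.} Let $\nu_\kappa\in\Z^n$ be the sum over $l$ of the diagonals of the $\overline e_{\kappa,l}$, regarded as vectors of zeros and ones. It lies in the convex hull of the permutations of $h_\kappa$. Choose $a\geq1$ such that each $a\nu_\kappa$ is a sum of $a$ permutations of $h_\kappa$.

Replace $K$ by $K(\varpi_K^{1/a})$ and $X(u)$ by $X(u^a)$. This changes neither $\Phi$ nor $\Psi^{-1}\cL$, and each $\kappa$ has $a$ extensions. Factor the new $X$ as in \eqref{factor}. Comparing valuations on the diagonal of $X\bmod\varpi$, we now have permutations $w_\kappa$ with
\begin{equation}\label{margins}
\sum_{\kappa\mid j}\nu_\kappa=\sum_{\kappa\mid j}w_\kappa h_\kappa\qquad\text{for every }j.
\end{equation}
Let $e'_{\kappa,l}$ be the diagonal idempotent supported on $\{i:(w_\kappa h_\kappa)_i\geq l\}$. Let $P'$ be a diagonal lift of the diagonal of $\overline P$. The expression $(e',P')$ is good.

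We join $(\overline e,\overline P)$ to $(\overline e',\overline P')$ by finitely many families over $\F[s]$, keeping the product upper triangular with constant diagonal. First multiply the $(i,i')$-entry of each matrix by $s^{i'-i}$. This joins all the matrices to their diagonals.

For each $j$, the diagonals of the $\overline e_{\kappa,l}$ with $\kappa\mid j$ are the columns of a matrix of zeros and ones. By \eqref{margins} it has the same row and column sums as the matrix given by $e'$. By Ryser's theorem \cite{Ry}, two such matrices are related by a sequence of interchanges of submatrices
$\bigl(\begin{smallmatrix}1&0\\0&1\end{smallmatrix}\bigr)\leftrightarrow\bigl(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\bigr)$.
Subdividing an interchange, we may assume that each column between the two concerned has equal entries in the two rows concerned. On the corresponding coordinate plane the intermediate factors are then scalar, and the two outer factors are $\diag(u,1)$ and $\diag(1,u)$. Conjugate both by an element of $\SL_2(\F[s])$ that equals $1$ at $s=0$ and a Weyl element at $s=1$. This performs the interchange and leaves the product constant.

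\emph{Step 4: lifting the chain.} Choose good lifts at the junctions, keeping $(e,P)$ and $(e',P')$ at the two ends. By Hensel's lemma for idempotents, each family lifts over $\cO\langle s\rangle$ with these values at $s=0,1$. Lemma \ref{periods} gives $(\Phi,Y)$ for each lifted family. At a junction, $\Phi$ and $Y\cL$ agree on the two sides, since they depend only on $X$.

Each family is good outside finitely many points, so we pass to an interval $A$ on which it is good everywhere. A matrix over $A\llbracket z\rrbracket$ with the same elementary divisors at all closed points has a Smith normal form. To see this, divide by the smallest power of $z$, diagonalize the constant term, which has constant rank over the principal ideal domain $A$, and use induction on the size. Applying this to $X$ at each $\kappa$ gives $Y\cL=g\Lambda$ with $g\in\GL_n(B^+_{\dR,A})$.

At a junction the two matrices $g_0,g_1$ may differ, although $g_0\Lambda=g_1\Lambda$. Insert there a family with $(\Phi,Y)$ constant and $g=(1-s)g_0+sg_1$, over an interval on which $\det g$ is a unit. Then $g_0^{-1}g$ preserves $\Lambda$ and has unit determinant, so $g\Lambda=Y\cL$ again. Insert such families at the two ends as well, so that the first $g$ lies in $\GL_n(K\otimes E)$ and describes the Hodge filtration of $\rho$, and the last is a tuple of permutation matrices.

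\emph{Step 5: approximation.} By Colmez's theorem, each $g$ can be approximated modulo $t^r$ by some $g'\in M_n(K'\otimes A)$, with $K'/K$ finite. Adding a small polynomial of degree one in $s$, we arrange that the $g'$ agree at the junctions and equal $g$ at the two ends. A good enough approximation is invertible over $B^+_{\dR,A}$, hence over $K'\otimes A$.

Apply Lemma \ref{perturb} with $\gamma=g'g^{-1}$, and then Lemma \ref{family} with $N=0$. We obtain crystalline paths whose filtered $\varphi$-modules agree at the junctions. The first is that of $\rho|_{G_{K'}}$. The last has diagonal Frobenius and is filtered by coordinate subspaces, so it comes from a sum of characters.
\end{proof}

\subsection{Components after base change}

\begin{theorem}\label{local}
Let $\cC$ be an irreducible component of $\Spec R^{\lambda,\tau}(\brho)$. There are a finite extension $K'/K$ trivializing $\brho$ and $\tau$, and crystalline representations $x,y:G_{K'}\to1+\varpi M_n(\cO)$ with $y$ diagonal, such that the following hold over every finite extension $K''/K'$.
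\begin{enumerate}
\item[(i)] Restriction maps $\cC$ into a component of the semi-stable lifting ring of the trivial representation, and this component contains $x$.
\item[(ii)] Frobenius has distinct eigenvalues on $\WD(x)$.
\item[(iii)] The points $x$ and $y$ lie on one component of the crystalline lifting ring.
\end{enumerate}
\end{theorem}

\begin{proof}
We may first restrict to a field trivializing $\brho$ and $\tau$, and replace $\cC$ by a component containing its image. Choose a regular closed point $\rho$ of $\cC[1/p]$ such that no two eigenvalues of Frobenius on $\ker N$, counted with multiplicity, have ratio in $\mu_\infty q^\Z$. By Lemma \ref{types} this excludes countably many proper closed subsets. Noether normalization and Baire's theorem show that such a point exists. Over every finite extension, $\rho$ has distinct Frobenius eigenvalues and is a regular point by (W2).

Join $\rho$ to $x$ by Proposition \ref{killN}, and $x$ to $y$ by Proposition \ref{diag}. Then (ii) holds. By continuity we may choose $K'$ so that each path takes values in $1+\varpi M_n(A^\circ)$. Each path then defines a map from the semi-stable, or crystalline, lifting ring over $K''$ to the domain $A$, so it lies in one component. The unique component through $\rho$ contains both the image of $\cC$ and the first path, which proves (i). Regularity of the crystalline generic fibre gives (iii).
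\end{proof}

\begin{remark}\label{det}
(a) Suppose that $p\nmid n$. The determinants of the lifts of given weight and inertial type differ by unramified characters with trivial reduction, and these have unique $n$-th roots with trivial reduction. So $R^{\lambda,\tau}(\brho)$ is a power series ring in one variable over its quotient with fixed determinant. Everything above therefore holds with fixed determinant.

(b) Components are stable under conjugation by matrices congruent to $1$ \cite[\S1.2]{BGGT}. When $\brho$ is trivial they are stable under all conjugations. Indeed, the conjugates of a regular point form a family over the $p$-adic completion of $\cO[\GL_n]$, which is a domain.
\end{remark}

\section{The global deformation rings and patched modules}

Throughout Sections 3 and 4, $m$ is a prime larger than $p$. In particular $m$ is odd. A weight $\lambda$ for $\GL_m$ is \emph{centred} if $\sum_i\lambda_{\kappa,i}=0$ for all $\kappa$. A de Rham representation has \emph{centred weight} $\lambda$ if its Hodge--Tate weights are $\lambda_{\kappa,i}+(m+1)/2-i$.

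\subsection{Induced residual representations}

A \emph{global datum} consists of a CM extension $F/F^+$ unramified at all finite places, a cyclic extension $L^+/F^+$ of degree $m$, and a character $\bchi:G_L\to\F^\times$, where $L=L^+F$. Writing $\br=\Ind_{G_L}^{G_F}\bchi$, we require:
\begin{itemize}
\item $\bchi\,\bchi^c=1$, and $\bchi$ is trivial on $\A_F^\times$, so that $\br^c\simeq\br^\vee$ and $\det\br=1$;
\item the places of $F^+$ above $p$ split completely in $L$, and $\br$ is unramified outside $p$;
\item some element of $\br(G_{L(\zeta_p)})$ has distinct eigenvalues.
\end{itemize}
Then $F^+\neq\Q$, the group $\br(G_F)$ has order prime to $p$, and $\br|_{G_{F(\zeta_p)}}$ is absolutely irreducible. Above each place $v$ of $F^+$ that splits in $F$ we fix a place $\tilde v$.

A datum restricts to a datum over any totally real extension of $F^+$ linearly disjoint from the field cut out by $\br$ and $\zeta_p$. By \cite[Lemma 4.1.2]{CHT}, there are such extensions that are solvable and have prescribed Galois completions at finitely many places. \emph{Base change} will mean a succession of these.

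\begin{lemma}\label{datum}
Let $\bchi_1,\dots,\bchi_m:G_K\to\F^\times$ have product $1$. There are a global datum and a place $v\mid p$ with $F_{\tilde v}\simeq K$ and $\br|_{G_K}\simeq\bigoplus\bchi_i$.
\end{lemma}

\begin{proof}
Take a totally real field with a completion isomorphic to $K$, and distinct primes $l,l'\equiv-1\pmod{8p}$. Adjoin $\sqrt{ll'}$ to obtain $F^+$, and put $F=F^+(\sqrt{-l})=F^+(\sqrt{-l'})$. By the Grunwald--Wang theorem, choose $L^+$ split above $p$. Let $\eta$ generate $\Gal(L/F)$.

Choose a place $v_0\nmid p$ that splits completely in $L$ and has norm $\equiv1\pmod m$. Let $\psi$ be a mod $p$ character of $(F^+_{v_0})^\times$ of order $m$ which is ramified. We prescribe the characters $\bchi_i$ at the $m$ places above $\tilde v$, and the characters $\psi^i$ at the $m$ places above $\tilde v_0$. Both tuples have product $1$. A finite order character $\alpha$ of $G_L$ can be prescribed at finitely many places \cite[Lemma 4.1.1]{CHT}, so the tuples are realized by some $\bchi=\alpha^{(1-c)(1-\eta)}$.

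Inertia at $v_0$ supplies an element with distinct eigenvalues. A base change that is split above $p$ then removes the ramification outside $p$.
\end{proof}

\begin{lemma}\label{CM}
Let integers $h_\iota$ be given for the embeddings $\iota:L\to\bQp$. Assume that $h_{\iota c}=-h_\iota$, and that they have sum zero above each embedding of $F$. Then $\bchi$ has a de Rham lift $\chi$ with these Hodge--Tate weights, such that $\chi\chi^c=1$ and $\chi|_{\A_F^\times}=1$. After base change, $\chi$ is crystalline above $p$ and unramified elsewhere.
\end{lemma}

\begin{proof}
Let $U(1)$ be the norm one torus of $L/L^+$. Every character of $U(1)(L^+\otimes\mathbb R)$ extends to the compact group $U(1)(L^+)\backslash U(1)(\A_{L^+})$. Composing with $z\mapsto z/z^c$ gives algebraic characters $\beta$ with $\beta\beta^c=1$ and arbitrary weights satisfying $b_{\iota c}=-b_\iota$. By the hypothesis on the sums, we can arrange that $\beta^{1-\eta}$ has weights $h$. Multiply it by the Teichm\"uller character that makes its reduction $\bchi$. The last assertion holds because $\chi$ is potentially crystalline above $p$ and finitely ramified elsewhere.
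\end{proof}

\subsection{Deformation rings}

Let $\mathcal G=\SL_m\rtimes\{1,\jmath\}$, with $\jmath$ acting by inverse transpose. Let $r$ be a conjugate self-dual lift of $\br$ of determinant $1$. Since $p\nmid m$, the matrix realizing the duality can be normalized to have determinant $1$, uniquely once its reduction is fixed. It is symmetric because $m$ is odd. So $\br$ extends to $G_{F^+}\to\mathcal G(\F)$, and the deformations of this extension are the conjugate self-dual deformations of $\br$ of determinant $1$. The $G_{F^+}$-module $W=\mathfrak{sl}_m(\F)$ is self-dual under the trace form.

A \emph{Taylor--Wiles place} is a place $v$ of $F^+$ that splits in $F$, has norm $q_v\equiv1\pmod p$, and is such that $\br(\mathrm{Frob}_{\tilde v})$ has distinct eigenvalues. We fix an ordering of them. Every lift at such a place is a sum of $m$ characters. Hence the lifting ring with determinant $1$ is a power series ring in $m^2-1$ variables over $\cO[\Delta_v]$, where $\Delta_v$ is the maximal $p$-quotient of $(k_v^\times)^m/k_v^\times$.

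Fix one Taylor--Wiles place $v_1$. Put $S=\{v\mid p\}\cup\{v_1\}$ and $\Sigma=S\cup\{v\mid\infty\}$. Let $R_v$ be the ring of $\mathcal G$-valued lifts at $v$, and put
\[R^\loc=\widehat{\textstyle\bigotimes}_{v\in\Sigma}R_v,\qquad b=(m^2-1)|\Sigma|.\]
For $v\mid\infty$, a lift is a symmetric matrix of determinant $1$. As $p\nmid m$, the ring $R_v$ is then formally smooth of relative dimension $m(m+1)/2-1$, also when $p=2$.

Let $\lambda=(\lambda_v)_{v\mid p}$ be centred. A \emph{$\lambda$-component} is a closed subscheme $\cC=\prod_v\cC_v$ of $\Spec R^\loc$ of the following form. For $v\mid p$, $\cC_v$ is a component of the ring of lifts of determinant $1$, centred weight $\lambda_v$ and some inertial type. For the other $v$, it is a component of $\Spec R_v$. Then $\cC$ is integral \cite[Lemma 3.3]{BGHT}, and
\[\dim\cC=1+(m^2-1)|S|+[F^+:\Q]\Bigl(\frac{m(m-1)}2+\frac{m(m+1)}2-1\Bigr)=1+b.\]

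For a finite set $Q$ of Taylor--Wiles places outside $S$, let $R_Q$ classify the deformations unramified outside $\Sigma\cup Q$. Framing at $\Sigma$ gives an $R^\loc$-algebra $R_Q^\square\simeq R_Q\llbracket z_1,\dots,z_b\rrbracket$. Write $R=R_\emptyset$ and $g=\dim H^1(G_{F^+,\Sigma},W(1))$.

\begin{lemma}\label{TW}
(i) $R^\square_\emptyset$ is a quotient of $R^\loc\llbracket x_1,\dots,x_g\rrbracket$ by an ideal with $g$ generators.

(ii) For each $j\geq1$ there is a set $Q_j$ of $g$ Taylor--Wiles places with $q_v\equiv1\pmod{p^j}$, such that $R^\square_{Q_j}$ is topologically generated over $R^\loc$ by $g(m-1)$ elements.
\end{lemma}

\begin{proof}
As in \cite[\S2.2]{CHT}, the relative tangent and obstruction spaces are $H^1$ and $H^2$ of the mapping fibre of
\[C^\bullet(G_{F^+,\Sigma\cup Q},W)\to\bigoplus_{v\in\Sigma}C^\bullet(G_{F_v^+},W).\]
Because the infinite places are included, the Poitou--Tate sequence and the Greenberg--Wiles formula apply for every $p$. The former shows that this $H^2$ has dimension $g$ when $Q=\emptyset$. Neither $W$ nor $W(1)$ has global invariants, and at $v\in Q$ the local groups satisfy $h^1-h^0=m-1$. So the latter shows that this $H^1$ has dimension
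\[|Q|(m-1)+\dim\ker\Bigl(H^1(G_{F^+,\Sigma},W(1))\to\bigoplus_{v\in Q}H^1(G_{F^+_v},W(1))\Bigr).\]
This proves (i). For (ii), it suffices to show that each non-zero class $z$ stays non-zero at infinitely many Taylor--Wiles places with $q_v\equiv1\pmod{p^j}$.

The group $H=\br(G_{F(\zeta_{p^j})})$ equals $\br(G_{F(\zeta_p)})$, since the latter has order prime to $p$. Let $M$ be the field cut out over $F(\zeta_{p^j})$ by $\br$. Then $H$ is normal in $\Gal(M/F^+)$, has order prime to $p$, and satisfies $W^H=0$. Hence $H^1(\Gal(M/F^+),W(1))=0$, and $z(\xi)\neq0$ for some $\xi\in G_M$.

The algebras $\F[a]$, for $a\in H$ with distinct eigenvalues, span $M_m(\F)$. Indeed, one of them is the diagonal algebra, every non-diagonal element of $H$ has characteristic polynomial $X^m-\text{const}$, and $H$ is absolutely irreducible. Choose $a$ such that $z(\xi)$ is not orthogonal to $\F[a]$ under the trace form. Then $z(\xi)\notin(a-1)W$. Lift $a$ to $\tilde a\in G_{F(\zeta_{p^j})}$. One of $z(\tilde a)$ and $z(\xi\tilde a)$ lies outside $(a-1)W$, and Chebotarev's theorem finishes the proof.
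\end{proof}

\subsection{Automorphic forms}

Let $G/F^+$ be the definite unitary group of the form $\sum_{i=1}^mx_ix_i^c$, and let $Z_G$ be its centre. It is unramified at all finite places, and $G(F_v^+)=\GL_m(F_{\tilde v})$ at split places. The letter $\Pi$ denotes a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_m(\A_F)$ with trivial central character. We use the following theorems, none of which restricts $p$.
\begin{enumerate}
\item[(A1)] There is $r_\Pi:G_F\to\SL_m(\bQp)$, de Rham above $p$ with the weights given by $\Pi_\infty$, such that $\WD(r_\Pi|_{G_{F_w}})^{\rm F\text{-}ss}=\rec(\Pi_w)$ at every finite place $w$. See \cite[\S2.1]{BGGT} and \cite{Ca}; we have twisted by $\epsilon^{(m-1)/2}$.
\item[(A2)] Base change is a bijection between the automorphic representations of $G$ that are spherical at inert places, have trivial central character and have irreducible Galois representation, and the $\Pi$ that are unramified at inert places and have $r_\Pi$ irreducible. It is compatible with the local components at split places, and these representations of $G$ have multiplicity one \cite[Corollaire 5.3, Th\'eor\`emes 5.4, 5.9]{La}.
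\item[(A3)] A conjugate self-dual representation that becomes irreducible and automorphic over a solvable CM extension is automorphic \cite[Lemma 1.4]{BGHT}. The representation $\Ind\chi$ given by Lemma \ref{CM} is automorphic when its weights are regular \cite{AC}.
\end{enumerate}

At a Taylor--Wiles place, let $U_1(v)$ be the kernel of the map from the upper Iwahori subgroup to $\Delta_v$. Let $U_Q^p$ be the level outside $p$ that is $U_1(v)$ at $Q\cup\{v_1\}$ and $G(\cO_{F_v^+})$ elsewhere. Let $J\subset\prod_{v\mid p}\GL_m(\cO_{F_{\tilde v}})$ be an open subgroup containing the scalars. Let $\Theta$ be a finite $\cO$-module with a continuous action of $J$ that is trivial on scalars. Consider the functions
\[f:G(F^+)Z_G(\A^\infty_{F^+})\backslash G(\A_{F^+}^\infty)/U^p_Q\to\Theta,\qquad f(xu)=u^{-1}f(x)\quad(u\in J).\]
Localize this module at the maximal ideal of the spherical Hecke algebra, at split places, attached to $\br$. For $v\in Q\cup\{v_1\}$, also localize with respect to the operators $T_a=[U_1(v)aU_1(v)]$, for $a$ diagonal and dominant, at the character given by the ordered eigenvalues of Frobenius. Call the result $M_Q(J,\Theta)$.

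If $r_\Pi$ lifts $\br$, then at a Taylor--Wiles place $\Pi_{\tilde v}$ is an irreducible tame principal series, and this localization cuts out one line. So if $\sigma$ is smooth and $\Theta$ is a lattice in $(V_\lambda\otimes\sigma)^\vee$, then
\begin{equation}\label{spectral}
M_Q(J,\Theta)\otimes\bQp=\bigoplus_\Pi\Hom_J(\sigma,\Pi_p),\qquad\Pi_p=\bigotimes_{v\mid p}\Pi_{\tilde v}.
\end{equation}
The sum is over those $\Pi$ for which $r_\Pi$ is a point of $R_Q$ of centred weight $\lambda$.

By (A1) and Carayol's theorem on representations with traces in a subring, $R_Q$ surjects onto the Hecke algebra of this module. The group $\Delta_Q=\prod_{v\in Q}\Delta_v$ acts through $R_Q$ by the diamond operators.

\begin{lemma}\label{control}
The functor $M_Q(J,-)$ is exact and takes values in $R_Q$-modules. If $\Theta$ is $\cO$-free, then $M_Q(J,\Theta)$ is free over $\cO[\Delta_Q]$. Its $\Delta_Q$-coinvariants are $M_\emptyset(J,\Theta)$, naturally in $\Theta$ and compatibly with Hecke operators above $p$.
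\end{lemma}

\begin{proof}
The image of $U_1(v_1)$ in $\mathrm{PGL}_m$ has pro-order prime to $p$. So the finite stabilizers in the double quotient have order prime to $p$, even with Iwahori level at $Q$. This gives exactness and freeness, and identifies the coinvariants under a subgroup of $\Delta_Q$ with the forms of the corresponding level. By exactness and passage to limits, the remaining assertions need only be checked for lattices in smooth representations.

We compare spherical and Iwahori level at $v\in Q$ by projecting to the localization. The two modules have equal rank by (A2). Modulo $\varpi$, the Iwahori--Hecke algebra is $\F[\Z^m\rtimes S_m]$. Before localizing at $v$, the module is the sum of $m!$ generalized eigenspaces for $\Z^m$, which $S_m$ permutes simply transitively. Spherical vectors are $S_m$-invariant, so they project injectively to each eigenspace. The projection is thus injective modulo $\varpi$, hence an isomorphism.
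\end{proof}

\subsection{Patching}

Put
\[R_\infty=R^\loc\llbracket x_1,\dots,x_{g(m-1)}\rrbracket,\qquad S_\infty=\cO\llbracket y_1,\dots,y_{g(m-1)},z_1,\dots,z_b\rrbracket,\]
and let $\fa=(y,z)\subset S_\infty$. We patch with an ultrafilter, following \cite[\S9]{Sc} and \cite{Man}. Choose surjections $R_\infty\to R_{Q_j}^\square$. Map $S_\infty$ to $R^\square_{Q_j}$ by sending the $1+y_i$ to generators of $\Delta_{Q_j}$, and lift these maps to $R_\infty$. By compactness, limits along a non-principal ultrafilter give a map $S_\infty\to R_\infty$ and a surjection $R_\infty\to R$ that kills $\fa$.

For $\Theta$ of finite length, take the ultraproduct over $j$ of the modules
\[M_{Q_j}(J,\Theta)\llbracket z\rrbracket/\bigl((1+y_i)^{p^c}-1,z_i^c\bigr)_i,\]
which have bounded length, and then the inverse limit over $c$. Extend to all $\Theta$ by $\varpi$-adic continuity. By Lemma \ref{control} we get an exact functor $M_\infty(J,-)$ to finite $R_\infty$-modules, with $M_\infty/\fa=M_\emptyset$. It takes lattices to finite free $S_\infty$-modules. Hecke operators above $p$ act on it, and identities between them and elements of $R^\loc$ persist if they hold at every level $Q_j$.

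For a $\lambda$-component $\cC$, let $\cC_\infty$ be its inverse image in $\Spec R_\infty$. It has the same dimension as $S_\infty$. Let $R^\cC$ be the quotient of $R$ defined by $\cC$. Call $\cC$ \emph{automorphic} if $R^\cC$ has a point of the form $r_\Pi$.

\begin{proposition}\label{rank}
Let $\Theta$ be a lattice in $(V_\lambda\otimes\sigma)^\vee$, and put $M=M_\infty(J,\Theta)$.
\begin{enumerate}
\item[(i)] The image of $R_\infty$ in $\mathrm{End}(M)$ is reduced. Its irreducible components are of the form $\cC_\infty$, with $\cC$ an automorphic $\lambda$-component.
\item[(ii)] If $r_\Pi$ is a point of $R^\cC$, the generic rank of $M$ on $\cC_\infty$ is $\dim\Hom_J(\sigma,\Pi_p)$. The same holds for direct summands of $M[1/p]$ cut out by Hecke operators above $p$.
\item[(iii)] Always $\dim R^\cC\geq1$. If $\cC$ is automorphic, then $R^\cC$ is finite over $\cO$ and all its $\bQp$-points are of the form $r_\Pi$.
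\end{enumerate}
\end{proposition}

\begin{proof}
By (A1) and \eqref{spectral}, $M$ is a module on the reduced union of the $\cC_\infty$ belonging to finitely many inertial types. Being free over $S_\infty$, it is maximal Cohen--Macaulay there. So its scheme-theoretic support is a reduced union of components. Each of these is finite and surjective over $S_\infty$, so it has a characteristic zero point above $\fa$. That point lies in the support of $M_\emptyset$, which proves (i).

A point $r_\Pi$ is regular on the union by (W2), so $M[1/p]$ is free near it. Its fibre there is given by \eqref{spectral}. This proves (ii).

By Lemma \ref{TW}(i), $\dim R^\cC+b\geq\dim\cC=1+b$. If $\cC$ is automorphic, (ii) lets us choose $\sigma$ so that $\cC_\infty$ lies in the support of $M$. Then $\cC_\infty$ is finite over $S_\infty$, so $R^\cC$ is finite over $\cO$. Moreover $\Spec R^\cC$ lies in the support of $M/\fa=M_\emptyset$.
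\end{proof}

\section{The support of the patched modules}

\subsection{Self-duality}

Let $J$ be the product of the upper Iwahori subgroups above $p$, let $\Theta$ be a lattice in $V_\lambda^\vee$, and put $M=M_\infty(J,\Theta)[1/p]$. The Iwahori--Hecke algebra $\cH=\bigotimes_{v\mid p}\cH_v$ over $E$ acts on $M$, since each of its elements has denominators bounded independently of $Q$.

In Bernstein's presentation, $\cH_v$ is generated by the simple generators $T_1,\dots,T_{m-1}$ of the finite Hecke algebra and by commuting units $X_1,\dots,X_m$, with $T_iX_iT_i=q_vX_{i+1}$. Up to a power of $q_v$, each $X_i$ is a quotient of two operators $T_a$ with $a$ dominant. The elements $\phi_i=T_iX_i-X_iT_i$ interchange $X_i$ and $X_{i+1}$, commute with the other $X_j$, and satisfy
\begin{equation}\label{intertwiner}
\phi_i^2=(X_i-q_vX_{i+1})(X_{i+1}-q_vX_i).
\end{equation}
By (A1), the polynomial $\prod_i(Y-X_i)$ acts as the characteristic polynomial of Frobenius on the family (W1). This holds at each level $Q_j$, hence on $M$.

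\begin{lemma}\label{dual}
There is a perfect $S_\infty[1/p]$-bilinear pairing $M\times M\to S_\infty[1/p]$ for which $R_\infty$ and all the $T_i$ and $X_i$ are self-adjoint.
\end{lemma}

\begin{proof}
Let $w_0$ be the antidiagonal permutation matrix. The involution $\theta(x)=w_0\,{}^tx^{-1}w_0$ of $G$ is defined over $F^+$ and preserves our levels. There is a non-degenerate form $\beta$ on $V_\lambda^\vee$ with $\beta(xe,\theta(x)e')=\beta(e,e')$. On the forms of level $Q$, before localization, put
\[\{f,f'\}=\sum_x|\Gamma_x|^{-1}\beta\bigl(f(x),f'(\theta x)\bigr).\]
Here $x$ runs over the double cosets and $\Gamma_x$ is the stabilizer, whose order is prime to $p$. The adjoint of a double coset operator $T_x$ is $T_{w_0{}^txw_0}$.

At $v\in S\cup Q$, the braid relations give
\[T_aT_{w_0}=T_{w_0}T_{w_0aw_0},\qquad T_sT_{w_0}=T_{w_0}T_{w_0sw_0}\]
for $a$ diagonal and dominant, and $s$ a simple reflection. The quadratic relations show that $T_{w_0}$ is invertible over $\Z[1/q_v]$. Both statements also hold at level $U_1(v)$; see \cite{Vi}.

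Let $\mathsf T$ be the product of the $T_{w_0}$ over $S\cup Q$, and put $(f,f')=\{f,\mathsf T^{-1}f'\}$. For this pairing the spherical operators, the $T_a$ and the $T_s$ are self-adjoint. In particular the diamond operators are self-adjoint, and $M_Q$ is an orthogonal summand on which $R_Q$ is self-adjoint.

After a fixed rescaling, the pairing gives an injection
\[M_Q\to\Hom_\cO(M_Q,\cO)=\Hom_{\cO[\Delta_Q]}(M_Q,\cO[\Delta_Q]).\]
Its cokernel is killed by a power of $p$ that depends only on $\beta$, $\Theta$ and the places above $p$. These maps therefore patch, and become an isomorphism after inverting $p$.
\end{proof}

\subsection{Raising the monodromy}

\begin{proposition}\label{raise}
Let $\cC^0$ and $\cC$ be $\lambda$-components, with $\cC^0$ crystalline above $p$. Suppose that they share a closed point $x$ of the generic fibre at which Frobenius has distinct eigenvalues for each $v\mid p$. If $\cC^0$ is automorphic, so is $\cC$.
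\end{proposition}

\begin{proof}
Lift $x$ to $R_\infty$. Let $\widehat R$ be the completion at $x$ of the generic fibre of the semi-stable quotient of $R_\infty$ of centred weight $\lambda$. Put $\widehat M=M\otimes\widehat R$.

A \emph{link} is a pair $l=(\alpha,\beta)$ of Frobenius eigenvalues of $x$ at one place $v\mid p$ with $\beta=q_v\alpha$. The eigenvalues lift to $\tilde\alpha,\tilde\beta\in\widehat R$. In an eigenbasis, $N$ has one entry $n_l$ for each link and no others. Put $u_l=\tilde\beta/\tilde\alpha-q_v$. The links form disjoint chains, so the $u_l$ are independent coordinates, and (W1) shows that $\widehat R$ is a power series ring over
\[E\llbracket(u_l,n_l)_l\rrbracket/(u_ln_l)_l.\]
Its components are indexed by the sets $I$ of links:
\[B_I=\{u_l=0\text{ for }l\in I,\ n_l=0\text{ for }l\notin I\}.\]
By hypothesis $B_\emptyset$ is in the support of $\widehat M$, and some $B_I$ maps to $\cC_\infty$. By Proposition \ref{rank}(i) and induction, it suffices to rule out the following situation: $B_I$ is in the support, $l\notin I$, and $B_{I\cup\{l\}}$ is not in the support.

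\emph{The generic fibre on $B_I$.} The links in $I$ divide the eigenvalues into segments $(\alpha,q_v\alpha,\dots)$. At the generic point of $B_I$ there are no further ratios equal to $q_v$. So the representation $\pi$ induced from the corresponding twisted Steinberg representations is irreducible and generic \cite{Ze}. We claim that the geometric generic fibre $V$ of $\widehat M$ on $B_I$ is the $\cH$-module $\pi^J$.

By Proposition \ref{rank}(i), the component below $B_I$ contains a point $r_\Pi$. By Lemma \ref{types}, $\Pi_p$ has the same monodromy type as $\pi$. Proposition \ref{rank}(ii) then shows that $V\simeq\pi^J$ as modules over the finite Hecke algebra. In particular $V$ contains the sign character. Also $V$ has the same central character as $\pi^J$. The principal series with this central character contains the sign character exactly once, so $\pi^J$ is the only simple module with both properties. Thus $\pi^J$ is a constituent of $V$, and the claim follows by comparing dimensions.

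By the geometric lemma \cite{BZ}, the joint eigenvalues of the $X_i$ on $V$ are the shuffles of the segments, each with multiplicity one. The link $l=(\alpha,\beta)$ joins the end of one segment to the start of another. Choose a shuffle $w$ in which these two segments are concatenated, with $\alpha,\beta$ in positions $i,i+1$. Interchanging these two entries gives another shuffle $w'$.

\emph{The parity argument.} Localize and complete $\widehat M$ at the generic point of $B_I\cap B_{I\cup\{l\}}$. Only these two components pass through that point. By our assumption the result $M'$ is a free module over the completed local ring $A$ of $B_I$. This is a discrete valuation ring with uniformizer $u_l$.

The image of $R_\infty$ in $\mathrm{End}(M)$ is finite over $S_\infty$ and acts by self-adjoint operators. So each of our two completions is an orthogonal summand of a base change along $S_\infty$. Hence Lemma \ref{dual} gives a perfect pairing on $M'$ with values in a discrete valuation ring $A_0$ over which $A$ is finite, and $A$ is self-adjoint. Since $\Hom_{A_0}(A,A_0)\simeq A$, we obtain a perfect $A$-bilinear pairing on $M'$.

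The eigenvalues of the $X_j$ are distinct in the residue field, so $M'$ is the orthogonal sum of its joint eigenspaces. Those for $w$ and $w'$ have rank one. Choose generators $e,e'$; then $(e,e)$ and $(e',e')$ are units. Write $\phi_ie=ae'$ with $a\in A$. The adjoint of $\phi_i$ is $-\phi_i$, so \eqref{intertwiner} gives
\[a^2(e',e')=-(e,\phi_i^2e)=-(\tilde\alpha-q_v\tilde\beta)(\tilde\beta-q_v\tilde\alpha)(e,e).\]
The left side has even valuation. The right side is a unit multiple of $u_l$, because $q_v^2\neq1$. This is a contradiction.
\end{proof}

\subsection{Full support}

The next proof uses the method of Khare and Wintenberger \cite{KW}, as in \cite{BGGT}.

\begin{theorem}\label{support}
For every global datum and every centred $\lambda$, all $\lambda$-components are automorphic.
\end{theorem}

\begin{proof}
Let $\cC$ be a $\lambda$-component. Make a base change whose completions above $p$ contain the fields given by Theorem \ref{local} for the $\cC_v$, and which kills the finite inertia of the universal lift at $v_1$. At each place $w\mid p$ we get points $x_w$ and $y_w$ as in that theorem. By Remark \ref{det}(b), the choice of decomposition groups does not matter.

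Lemma \ref{CM} gives a character $\chi$ whose components at the $m$ places above $\tilde w$ have the same weights as the diagonal entries of $y_w$. After a further base change, to $F'$ say, $\chi$ is crystalline above $p$ and unramified elsewhere. Then $\Ind\chi$ is locally conjugate to a representation that differs from $y_w$ by unramified twists of the diagonal entries, with trivial reduction. So it lies on the same crystalline component as $y_w$ and $x_w$.

Choose an auxiliary place for $F'$, and take the unramified component there. By (A3), the crystalline $\lambda$-component through $(x_w)$ is automorphic. Restriction maps $\cC$ into a semi-stable component $\cC'$ through $(x_w)$. By Proposition \ref{raise}, $\cC'$ is automorphic. So the corresponding global ring $R'$ over $F'$ is finite over $\cO$, and all its $\bQp$-points are automorphic.

Restriction defines a map $R'\to R^\cC$, and this map is finite. Indeed, modulo a prime of $R^\cC/\mathfrak m_{R'}R^\cC$ the universal representation has finite image. Its traces are then algebraic over $\F$, so they lie in $\F$. By Carayol's theorem the traces generate $R^\cC$ topologically, so the prime is maximal.

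Thus $R^\cC$ is finite over $\cO$. As it has dimension at least one, it has a $\bQp$-point. This point is automorphic over $F'$, hence over $F$ by (A3).
\end{proof}

\section{Proof of the Breuil--M\'ezard conjecture}

We return to an arbitrary dimension $n$, and put
\[\cZ(\lambda,\sigma;\brho)=\sum_\ft\langle\sigma,\ft\rangle\,\cZ(R^{\lambda,\ft}(\brho)/\varpi).\]
The essential case of Theorem \ref{main} is the following.

\begin{proposition}\label{split}
Let $\brho$ be a direct sum of $n$ characters. Let $(\lambda_i,\sigma_i)$ be finitely many pairs and let $c_i\in\Z$. If $\sum_ic_i[\overline{V_{\lambda_i}\otimes\sigma_i}]$ is the class of a representation, possibly zero, then the cycle $\sum_ic_i\cZ(\lambda_i,\sigma_i;\brho)$ is effective, possibly zero.
\end{proposition}

\subsection{Enlarging the dimension}

Choose a prime $m>\max(p,n+1)$ and write $m=a+n+1$, so that $a\geq1$. Put
\[\brho'=\brho_1\oplus\dots\oplus\brho_{a+2}.\]
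Here $\brho_1,\dots,\brho_a$ are unramified characters, $\brho_{a+1}=\brho$, and $\brho_{a+2}$ is the character that makes $\det\brho'=1$. For a general choice of the first $a$ characters, the following holds.
\begin{enumerate}
\item[(G)] If $\psi,\psi'$ are characters occurring in different blocks, then $(\psi/\psi')(\varpi_K)$ is different from $1$ and $\omega(\varpi_K)^{\pm1}$.
\end{enumerate}
Let $P=M_PN_P\subset\GL_m$ be the upper parabolic subgroup with these blocks. Let $m_j$ be the total size of the first $j$ blocks.

For each $\lambda$ among the $\lambda_i$, define a centred weight $\lambda'$ through its Hodge--Tate weights. The first $a$ are multiples of $q-1$, independent of $\kappa$ and $i$. The next $n$ are $\lambda_{\kappa,l}+n-l$. The last one makes the sum zero. We take the first $a$ so large and so far apart that every weight in one block exceeds every weight in the next by at least $2$.

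Consider the lifts of $\brho'$ of determinant $1$ that preserve a lift of the standard flag of type $P$, and whose first $a$ graded pieces are crystalline characters of the weights just chosen. By (G) the lifted flag is unique, so these lifts are classified by a quotient $R^P$ of $R^\square(\brho')$.

The flag is the image of the standard one under a unique element of the opposite unipotent radical. This frames the graded pieces. The $n$-dimensional piece $r^\flat$ of a lift $r$ therefore defines a map
\[R^\square(\brho)\to R^P.\]
By (G) and local duality, $H^2(G_K,\Hom(\brho_j,\brho_{j'}))=0$ for $j\neq j'$. So this map is formally smooth. By the Euler characteristic formula its relative dimension is $a+(2+[K:\Q_p])\dim N_P$.

Let $\cD$ be a component of some $R^{\lambda,\tau}(\brho)$, and let $\cD^P$ be its inverse image in $\Spec R^P$. The characteristic zero points of $\cD^P$ are de Rham, because $H^1(G_K,B_\dR^+\otimes V)=0$ when $V$ is de Rham with positive Hodge--Tate weights. They have centred weight $\lambda'$ and a fixed inertial type. Since $m^2=n^2+a+1+2\dim N_P$, we find
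\[\dim\cD^P=1+(m^2-1)+[K:\Q_p]m(m-1)/2.\]
So $\cD^P$ is a component of a lifting ring of $\brho'$ of centred weight $\lambda'$. Call a lift $r$ \emph{ordinary} if it lies on one of the $\cD^P$; equivalently, $r$ is a point of $R^P$ and $r^\flat$ has weight $\lambda$.

By Lemma \ref{datum}, choose a global datum and $v\mid p$ with $\br|_{G_{F_{\tilde v}}}\simeq\brho'$. At each other place $v'\mid p$, the representation $\br$ is a sum of characters. Fix there a centred weight in which it has a crystalline lift of determinant $1$, a lattice in the dual of the algebraic representation, and maximal compact level. These data stay fixed and are omitted from the notation.

\subsection{Ordinary parts}

The group $M_P(\cO_K)$ is the product of $(\cO_K^\times)^a$, $\GL_n(\cO_K)$ and the scalars. For $\sigma$ among the $\sigma_i$, let $\sigma'$ be its extension that is trivial on the first and third factors. Choose $c\geq1$ such that all the $\sigma'_i$ factor through $M_P(\cO_K/\varpi_K^c)$. Let $J\subset\GL_m(\cO_K)$ be the inverse image of $P(\cO_K/\varpi_K^c)$. Representations of $M_P(\cO_K/\varpi_K^c)$ are regarded as representations of $J$.

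For $1\leq j\leq a+1$ put $z_j=\diag(\varpi_K1_{m_j},1_{m-m_j})$ and
\[U_j=\sum_{u\in N_P(\cO_K)/z_jN_P(\cO_K)z_j^{-1}}uz_j.\]
To let $U_j$ act on automorphic forms we must specify the action of $z_j$ on the coefficients. On representations of $M_P(\cO_K/\varpi_K^c)$ it acts trivially. On $V_{\lambda'}^\vee$ it acts by $\lambda'(z_j)$ times the algebraic action. This preserves any lattice coming from an algebraic representation over $\cO$, and we use such lattices.

The $U_j$ commute. Let $(-)^\ord$ be the direct summand on which, for every $j$, the operator $U_j$ has residual eigenvalue
\[\bigl(\omega^{-m_j(m-m_j)/2}\det\brho_1\cdots\det\brho_j\bigr)(\varpi_K).\]

\begin{lemma}\label{ordinary}
Suppose that $r=r_\Pi|_{G_K}$ lifts $\brho'$ and has centred weight $\lambda'$. Then $\Hom_J(\sigma',\Pi_{\tilde v})^\ord$ vanishes unless $r$ is ordinary. If $r$ is ordinary, then $r^\flat$ is a regular point, and this space has dimension $\langle\sigma,\ft\rangle$, where $\ft$ is the monodromy type of $r^\flat$.
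\end{lemma}

\begin{proof}
By Jacquet's lemma, the part of $\Hom_J(\sigma',\Pi_{\tilde v})$ on which the $U_j$ are invertible is $\Hom_{M_P(\cO_K)}(\sigma',r_P\Pi_{\tilde v})$. Here $r_P$ is the normalized Jacquet functor, and $U_j$ acts as $\lambda'(z_j)\delta_P^{-1/2}(z_j)z_j$.

The generic representation $\Pi_{\tilde v}$ is induced from essentially square-integrable representations attached to segments. By \cite{BZ,Ze}, $r_P\Pi_{\tilde v}$ has a filtration with one piece $\pi_1\otimes\dots\otimes\pi_{a+2}$ for each way of cutting the segments among the blocks. Let $\omega_{\pi_l}$ denote the central characters, and let $h_{\kappa,1}>\dots>h_{\kappa,m}$ be the Hodge--Tate weights of $r$. On such a piece $U_j$ has eigenvalue
\begin{equation}\label{eigen}
\epsilon(\varpi_K)^{-m_j(m-m_j)/2}\cdot\prod_{l\leq j}\omega_{\pi_l}(\varpi_K)\cdot\prod_\kappa\prod_{i\leq m_j}\kappa(\varpi_K)^{h_{\kappa,i}}.
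\end{equation}
The middle factor is the determinant of a Frobenius element on an $m_j$-dimensional part of the semisimplified Weil representation of $r$. So the valuation of \eqref{eigen} is a positive multiple of the difference between a sum of $m_j$ Newton slopes of $D_{\rm pst}(r)$ and the value of its Hodge polygon at $m_j$.

The Newton polygon lies above the Hodge polygon, which has a vertex at $m_j$. Hence \eqref{eigen} is a unit exactly when the polygons meet at $m_j$ and the chosen slopes are the $m_j$ smallest. In that case the Newton polygon has a vertex there too. The part of smallest slopes is then a weakly admissible subobject. It defines a subrepresentation $r_j\subset r$ with the $m_j$ largest weights at each $\kappa$, and \eqref{eigen} equals $(\epsilon^{-m_j(m-m_j)/2}\det r_j)(\varpi_K)$.

Thus there is a piece with all eigenvalues units if and only if $r$ has a flag $(r_j)$ of this kind, and that piece is unique. The gaps between the weights force the slopes in different blocks to differ by at least $2$. So $\WD(r)$ is the direct sum of the $\WD(r_j/r_{j-1})$, and $\pi_j$ is the generic representation attached to the $j$-th summand. In particular the $n$-dimensional graded piece satisfies the condition in (W2).

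By (G), the eigenvalues have the prescribed reductions exactly when the flag lifts the standard one. Finally, $\Hom_{M_P(\cO_K)}(\sigma',\bigotimes\pi_j)$ vanishes unless $\pi_1,\dots,\pi_a$ are unramified, that is, unless the first $a$ characters are crystalline. In that case it equals $\Hom_{\GL_n(\cO_K)}(\sigma,\pi_{a+1})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{split}]
Let $B$ be the quotient of $R_\infty$ obtained by taking $R^P$ at $v$ and the chosen crystalline rings at the other places above $p$. It is a faithfully flat $R^\square(\brho)$-algebra. Write $\mathrm{pr}^*$ for the flat pull-back of cycles to $B$.

Let $\Theta_i$ be a lattice in $(V_{\lambda'_i}\otimes\sigma'_i)^\vee$, taken as a tensor product of lattices. By Theorem \ref{support}, every $\lambda'_i$-component contains a point $r_\Pi$. This point is regular, so it is ordinary exactly when the factor at $v$ of its component is one of the $\cD^P$.

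Proposition \ref{rank}(ii) and Lemmas \ref{ordinary} and \ref{types} now give all the generic ranks of $M_\infty(J,\Theta_i)^\ord$. The rank is $\langle\sigma_i,\ft\rangle$ if the factor at $v$ is $\cD^P$ with $\cD$ of type $\ft$, and the other factors above $p$ are crystalline. Otherwise it is zero. The module is $\cO$-flat, so its cycle determines that of its reduction \cite[\S2.2]{EG14}:
\begin{equation}\label{pull}
\cZ\bigl(M_\infty(J,\Theta_i/\varpi)^\ord\bigr)=\mathrm{pr}^*\cZ(\lambda_i,\sigma_i;\brho).
\end{equation}

Let $\Theta_i^P$ be the image of $\Theta_i$ in $(V_{\lambda'_i}^{N_P}\otimes\sigma'_i)^\vee$. Modulo $\varpi$, the surjection $\Theta_i\to\Theta_i^P$ commutes with $J$ and with the $z_j$, which act trivially on the target. The product of the $z_j$ acts on each weight space of the kernel by an element of $\varpi\cO$. So the product of the $U_j$ kills the forms with values in the kernel modulo $\varpi$, and
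\[M_\infty(J,\Theta_i/\varpi)^\ord=M_\infty(J,\Theta_i^P/\varpi)^\ord.\]

As a representation of $(\cO_K^\times)^a\times\GL_n(\cO_K)$, the space $V_{\lambda'_i}^{N_P}\otimes\sigma_i'$ is the twist of $V_{\lambda_i}\otimes\sigma_i$ by an algebraic character independent of $i$. Hence $\sum_ic_i[\Theta_i^P/\varpi]$ is the class of a representation $\Theta$. The functor $M_\infty(J,-)^\ord$ is exact, so \eqref{pull} gives
\[\mathrm{pr}^*\sum_ic_i\cZ(\lambda_i,\sigma_i;\brho)=\cZ\bigl(M_\infty(J,\Theta)^\ord\bigr)\geq0.\]
Distinct primes pull back to non-zero effective cycles with no common component. The proposition follows.
\end{proof}

\subsection{Conclusion}

For Conjecture \ref{conj} alone, the stacks of Theorem \ref{known} suffice. The refined statement needs one more lemma.

\begin{lemma}\label{strata}
For each monodromy type $\ft=(\tau,N)$ there is an $\cO$-flat closed substack $\cX^{\lambda,\ft}\subset\cX^{\lambda,\tau}$ with versal rings $R^{\lambda,\ft}(\brho)$.
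\end{lemma}

\begin{proof}
Let $U=\Spf A\to\cX^{\lambda,\tau}$ be smooth. The ring $A$ is $\cO$-flat and topologically of finite type, hence excellent. Its completion $\widehat A_u$ at a closed point agrees with some $R^{\lambda,\tau}(\brho)$ up to formally smooth extension. So $A$ is reduced, and each minimal prime of $\widehat A_u$ has a type. We show that this type depends only on the minimal prime of $A$ below it.

Let $\Omega_\ft$ be the closure of the image of $\cW_\ft$ in the variety of semisimple representations of $W_K$ of inertial type $\tau$. A general point of $\Omega_\ft$ decomposes into segments in an evident way, so $\Omega_\ft$ determines $\ft$.

In the construction of \cite[\S\S4.5--4.8]{EG23}, $\cX^{\lambda,\tau}$ is the image of an $\cO$-flat stack of Breuil--Kisin--Fargues modules, under a proper morphism that is surjective on $\overline\Z_p$-points. The generic fibre of that stack carries a vector bundle with Frobenius and Galois descent data, specializing to $D_{\rm pst}$. So traces of elements of $W_K$ are analytic functions on it. By properness, the closed points of $\Spec A[1/p]$ whose Weil representation lies in $\Omega_\ft$ form a Zariski closed set.

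Now let two minimal primes of completions of $A$, of types $\ft$ and $\ft'$, lie above the same minimal prime $\mathfrak p$. The closed points on the first are Zariski dense in $\Spec(A/\mathfrak p)[1/p]$. So all closed points of this scheme map into $\Omega_\ft$. By Lemma \ref{types}, $\Omega_{\ft'}\subset\Omega_\ft$. By symmetry, $\ft=\ft'$.

Let $U^\ft\subset U$ be defined by the intersection of the minimal primes of type $\ft$. Its completed local rings are reduced, by excellence, so they correspond to the $R^{\lambda,\ft}(\brho)$. This description is compatible with smooth base change. Hence the $U^\ft$ descend to a closed substack.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Write $\cZ(\lambda,\sigma)$ for the right side of \eqref{maineq}. Cycles on $\cX_{n,\rm red}$ can be pulled back to $R^\square(\brho)$ \cite[\S8.3]{EG23}, and $\cZ(\lambda,\sigma)$ pulls back to $\cZ(\lambda,\sigma;\brho)$. Distinct components through $\brho$ pull back to non-zero effective cycles with no common component.

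Every component of $\cX_{n,\rm red}$ contains a successive extension of characters \cite[\S\S5.5, 6.5]{EG23}. Being closed, it also contains the semisimplification \cite[\S6.6]{EG23}. So a cycle is effective as soon as its pull-back at every direct sum of characters is effective.

By Proposition \ref{split}, $\sum c_i\cZ(\lambda_i,\sigma_i)$ is therefore effective whenever $\sum c_i[\overline{V_{\lambda_i}\otimes\sigma_i}]$ is the class of a representation. If this class is zero, the same applies to the $-c_i$, so the cycle is zero. By Brauer's theorem the reductions of smooth representations generate $\mathsf R(\GL_n(\cO_K))$. Hence \eqref{maineq} defines a unique homomorphism, and it takes representations to effective cycles.

Finally, $\cX^{\lambda,(\tau,0)}=\cX_\crys^{\lambda,\tau}$ and $\sum_N\cZ(\cX_\F^{\lambda,(\tau,N)})=\cZ(\cX^{\lambda,\tau}_\F)$, as one sees on versal rings. Taking $\sigma=\sigma^\crys(\tau)$ and $\sigma=\sigma(\tau)$ gives Conjecture \ref{conj}.
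\end{proof}

\section{Inner forms}

Let $G'$ and $J'$ be as in Theorem \ref{inner}. For a smooth representation $\sigma'$ of $J'$, the function $\ft\mapsto\dim\Hom_{J'}(\sigma',\pi'_\ft)$ has finite support. So there is a virtual smooth representation $\sigma$ of $\GL_n(\cO_K)$ with
\[\langle\sigma,\ft\rangle=\dim\Hom_{J'}(\sigma',\pi'_\ft)\qquad\text{for all }\ft.\]
We call $\sigma$ a \emph{transfer} of $\sigma'$. According to \cite[\S1]{Do}, the compatibility of such a transfer with reduction modulo $p$ was conjectured by Z.~Yao. It is proved there for division algebras, using type theory. Orbital integrals give the general case.

\begin{proposition}\label{transfer}
Let $\sigma_i$ be a transfer of $\sigma'_i$. If $\sum_ic_i[\overline{V_{\lambda_i}\otimes\sigma'_i}]=0$ in $\mathsf R(J')$, then $\sum_ic_i[\overline{V_{\lambda_i}\otimes\sigma_i}]=0$ in $\mathsf R(\GL_n(\cO_K))$.
\end{proposition}

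\begin{proof}
Let $f'_i$ be the function on $G'$ that equals $\tr\sigma'_i(x^{-1})/\mathrm{vol}(J')$ on $J'$ and vanishes elsewhere. Define $f_i$ on $\GL_n(K)$ from $\sigma_i$ in the same way.

By \cite{DKV}, there is a function $\tilde f_i$ on $\GL_n(K)$ whose regular semisimple orbital integrals are $(-1)^{n-r}$ times those of $f'_i$ on matching classes, and zero on the others. By the character identities of \cite{DKV} and Weyl's integration formula, its trace on a tempered irreducible representation of type $\ft$ is $\tr\pi'_\ft(f'_i)$. This is also the trace of $f_i$. By Kazhdan's density theorem \cite{Ka}, $f_i$ and $\tilde f_i$ have the same regular semisimple orbital integrals.

By \cite[\S3, Proposition 2]{Ko}, the matching extends to all semisimple elements. That is, $O_s(f_i)=0$ if the class of $s$ does not come from $G'$, and $O_s(f_i)=C_sO_{s'}(f'_i)$ if $s$ matches $s'$, with $C_s$ independent of $i$.

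A virtual representation of one of our compact groups has zero reduction if and only if its character vanishes on all elements of finite order prime to $p$. Let $s\in\GL_n(\cO_K)$ be such an element. Its conjugates under $\GL_n(K)$ that lie in $\GL_n(\cO_K)$ are already conjugate to it there. So $O_s(f_i)$ is $\tr\sigma_i(s^{-1})$ times a positive constant independent of $i$. We must therefore show that
\[\sum_ic_i\tr(s^{-1}\mid V_{\lambda_i})\,O_s(f_i)=0.\]
This is clear if $s$ does not come from $G'$. Otherwise $s$ and $s'$ have the same trace on each $V_{\lambda_i}$, as do their inverses. The sum is then a multiple of the orbital integral at $s'$ of the function
\[x\mapsto\sum_ic_i\tr(x^{-1}\mid V_{\lambda_i}\otimes\sigma_i')\qquad(x\in J').\]
By hypothesis this function vanishes on every conjugate of $s'$ in $J'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inner}]
If $\sigma$ is a transfer of $\sigma'$, the right side of the required formula is $\cyc[\overline{V_\lambda\otimes\sigma}]$, by Theorem \ref{main}. By Proposition \ref{transfer}, these cycles satisfy every linear relation satisfied by the classes $[\overline{V_\lambda\otimes\sigma'}]$. Those classes generate $\mathsf R(J')$ by Brauer's theorem, so $\cyc'$ exists and is unique.
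\end{proof}

\begin{thebibliography}{99}

\bibitem{Al} P.~Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).

\bibitem{AC} J.~Arthur, L.~Clozel, \emph{Simple algebras, base change, and the advanced theory of the trace formula}, Ann. of Math. Stud. 120 (1989).

\bibitem{BGGT} T.~Barnet-Lamb, T.~Gee, D.~Geraghty, R.~Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).

\bibitem{BGHT} T.~Barnet-Lamb, D.~Geraghty, M.~Harris, R.~Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. RIMS 47 (2011).

\bibitem{Ba} R.~Bartlett, \emph{Degenerating products of flag varieties and applications to the Breuil--M\'ezard conjecture}, Selecta Math. 30 (2024).

\bibitem{BLL} R.~Bartlett, B.~V.~Le Hung, B.~Levin, \emph{Resolutions of spaces of crystalline representations and modularity}, with an appendix by A.~Dotto, arXiv:2604.17466.

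\bibitem{BG} R.~Bellovin, T.~Gee, \emph{$G$-valued local deformation rings and global lifts}, Algebra Number Theory 13 (2019).

\bibitem{BZ} I.~Bernstein, A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups I}, Ann. Sci. \'ENS 10 (1977).

\bibitem{BD} C.~Breuil, Y.~Ding, \emph{Higher $\mathcal L$-invariants for $\GL_3(\Q_p)$ and local-global compatibility}, Camb. J. Math. 8 (2020).

\bibitem{BM} C.~Breuil, A.~M\'ezard, \emph{Multiplicit\'es modulaires et repr\'esentations de $\GL_2(\Z_p)$ et de $\Gal(\bQp/\Q_p)$ en $\ell=p$}, Duke Math. J. 115 (2002).

\bibitem{Ca} A.~Caraiani, \emph{Monodromy and local-global compatibility for $l=p$}, Algebra Number Theory 8 (2014).

\bibitem{CHT} L.~Clozel, M.~Harris, R.~Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).

\bibitem{Co} P.~Colmez, \emph{Une construction de $B^+_\dR$}, Rend. Semin. Mat. Univ. Padova 128 (2012).

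\bibitem{DKV} P.~Deligne, D.~Kazhdan, M.-F.~Vign\'eras, \emph{Repr\'esentations des alg\`ebres centrales simples $p$-adiques}, in Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann (1984).

\bibitem{Do} A.~Dotto, \emph{Breuil--M\'ezard conjectures for central division algebras}, arXiv:1808.06851.

\bibitem{EG14} M.~Emerton, T.~Gee, \emph{A geometric perspective on the Breuil--M\'ezard conjecture}, J. Inst. Math. Jussieu 13 (2014).

\bibitem{EG23} M.~Emerton, T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts}, Ann. of Math. Stud. 215 (2023).

\bibitem{FL} T.~Feng, B.~V.~Le Hung, \emph{Mirror symmetry and the Breuil--M\'ezard conjecture}, arXiv:2310.07006.

\bibitem{GG} T.~Gee, D.~Geraghty, \emph{The Breuil--M\'ezard conjecture for quaternion algebras}, Ann. Inst. Fourier 65 (2015).

\bibitem{GK} T.~Gee, M.~Kisin, \emph{The Breuil--M\'ezard conjecture for potentially Barsotti--Tate representations}, Forum Math. Pi 2 (2014).

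\bibitem{HT} Y.~Hu, F.~Tan, \emph{The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. \'ENS 48 (2015).

\bibitem{Ka} D.~Kazhdan, \emph{Cuspidal geometry of $p$-adic groups}, J. Analyse Math. 47 (1986).

\bibitem{KW} C.~Khare, J.-P.~Wintenberger, \emph{Serre's modularity conjecture II}, Invent. Math. 178 (2009).

\bibitem{Ki06} M.~Kisin, \emph{Crystalline representations and $F$-crystals}, in Algebraic geometry and number theory, Progr. Math. 253 (2006).

\bibitem{Ki08} M.~Kisin, \emph{Potentially semi-stable deformation rings}, J. Amer. Math. Soc. 21 (2008).

\bibitem{KiFM} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).

\bibitem{KiFF} M.~Kisin, \emph{Moduli of finite flat group schemes, and modularity}, Ann. of Math. 170 (2009).

\bibitem{Ko} R.~Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).

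\bibitem{La} J.-P.~Labesse, \emph{Changement de base CM et s\'eries discr\`etes}, in On the stabilization of the trace formula, Int. Press (2011).

\bibitem{LLLM} D.~Le, B.~V.~Le Hung, B.~Levin, S.~Morra, \emph{Local models for Galois deformation rings and applications}, Invent. Math. 231 (2023).

\bibitem{Man} J.~Manning, \emph{Patching and multiplicity $2^k$ for Shimura curves}, Algebra Number Theory 15 (2021).

\bibitem{Mat} K.~Matsumoto, \emph{On the classicality theorem and its applications to the automorphy lifting theorem and the Breuil--M\'ezard conjecture in some $\GL_2(\Q_{p^2})$ cases}, arXiv:2512.04641.

\bibitem{Pa15} V.~Pa\v{s}k\={u}nas, \emph{On the Breuil--M\'ezard conjecture}, Duke Math. J. 164 (2015).

\bibitem{Pa16} V.~Pa\v{s}k\={u}nas, \emph{On $2$-dimensional $2$-adic Galois representations of local and global fields}, Algebra Number Theory 10 (2016).

\bibitem{Ri} K.~Ribet, \emph{Congruence relations between modular forms}, Proc. ICM Warsaw 1983.

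\bibitem{Ry} H.~Ryser, \emph{Combinatorial properties of matrices of zeros and ones}, Canad. J. Math. 9 (1957).

\bibitem{SZ} P.~Schneider, E.-W.~Zink, \emph{$K$-types for the tempered components of a $p$-adic general linear group}, J. Reine Angew. Math. 517 (1999).

\bibitem{Sc} P.~Scholze, \emph{On the $p$-adic cohomology of the Lubin--Tate tower}, Ann. Sci. \'ENS 51 (2018).

\bibitem{Sh} J.~Shotton, \emph{The Breuil--M\'ezard conjecture when $l\neq p$}, Duke Math. J. 167 (2018).

\bibitem{Th} J.~Thorne, \emph{A $2$-adic automorphy lifting theorem for unitary groups over CM fields}, Math. Z. 285 (2017).

\bibitem{Tu3} S.-N.~Tung, \emph{On the automorphy of $2$-dimensional potentially semistable deformations of $G_{\Q_p}$}, Algebra Number Theory 15 (2021).

\bibitem{Tu2} S.-N.~Tung, \emph{On the modularity of $2$-adic potentially semi-stable deformations}, Math. Z. 298 (2021).

\bibitem{Vi} M.-F.~Vign\'eras, \emph{The pro-$p$-Iwahori Hecke algebra of a reductive $p$-adic group I}, Compos. Math. 152 (2016).

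\bibitem{Ze} A.~Zelevinsky, \emph{Induced representations of reductive $p$-adic groups II}, Ann. Sci. \'ENS 13 (1980).

\end{thebibliography}

\end{document}
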